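\documentclass[12pt,oneside,final]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\newtheorem{thr}{Theorem}[section]
\newtheorem{prp}[thr]{Proposition}
\newtheorem{lm}[thr]{Lemma}
\newtheorem{crl}[thr]{Corollary}
\numberwithin{equation}{section}
\newcommand{\da}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\dc}{i\partial\bar\partial}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\rmax}{\operatorname{max}\nolimits}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cC}{\mathcal C}
\newcommand{\ep}{\varepsilon}
\title[Monge-Amp\`ere operators]{Monge-Amp\`ere operators on almost complex manifolds of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{32W20, 32Q60, 32U05, 32U20}
\keywords{Monge-Amp\`ere operator, almost complex manifold, plurisubharmonic function, comparison principle}

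\begin{document}

\begin{abstract}
We define the Monge-Amp\`ere operators $(dd^cu)^n$ and $(\dc u)^n$ for locally bounded $J$-plurisubharmonic functions on almost complex manifolds of any dimension. The first satisfies the convergence theorems and the comparison principle of Bedford and Taylor. For the second, continuity along decreasing sequences and the domination principle each hold if and only if $n\leq2$ or $J$ is integrable.
\end{abstract}

\maketitle

\section{introduction}

The Monge-Amp\`ere operator of Bedford and Taylor (see \cite{bt1} and \cite{bt2}) has two counterparts on an almost complex manifold $(M,J)$ of complex dimension $n$, namely $(dd^cu)^n$ and $(\dc u)^n$. They differ because $\dc u$ is only the $(1,1)$ part of $dd^cu$. For $n=2$ Pli\'s \cite{pl1} showed that $(\dc u)^2$ is a measure for every continuous plurisubharmonic (psh) function $u$. The smoothing theorems of \cite{pl2} and \cite{hlp} extended this to psh functions in $W^{1,2}_{loc}$, and a capacity theory on surfaces was built in \cite{pl3}. Section 8 of \cite{pl3} singles out higher dimension as the main open problem, and asks whether the domination principle holds on surfaces. Here we define both operators in every dimension and answer that question.

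For an open set $D\subset M$ we write $\varliminf_{\da D}(u-v)\geq0$ if $\{u<v-\ep\}\Subset D$ for every $\ep>0$. An operator $\mathcal M$ satisfies the \emph{domination principle} if the following holds for every $D$ which carries a smooth strictly psh function: whenever $u,v$ are locally bounded and psh on $D$, $\mathcal M(u)\leq\mathcal M(v)$ and $\varliminf_{\da D}(u-v)\geq0$, then $v\leq u$. Our main results are the next two theorems.

\begin{thr}\label{A}
On any almost complex manifold the operator $(dd^cu)^n$ has a unique local extension to locally bounded psh functions, with values in positive regular Borel measures, which is weakly continuous along decreasing sequences. Moreover:\\
i) it is weakly continuous along sequences which increase almost everywhere;\\
ii) if $u,v$ are locally bounded and psh on $D$ and $\varliminf_{\da D}(u-v)\geq0$, then
$$\int_{\{u<v\}}(dd^cv)^n\leq\int_{\{u<v\}}(dd^cu)^n;$$
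iii) it satisfies the domination principle.
\end{thr}

\begin{thr}\label{B}
Let $u$ be a locally bounded psh function on an open subset of an almost complex manifold. Locally, among the weak limits of $(\dc u_j)^n$, where smooth psh functions $u_j$ decrease to $u$, there is a largest one. These limits define a regular Borel measure $(\dc u)^n$. It is the usual form if $u$ is smooth, and the measure of \cite{pl1} if $n=2$. The following conditions are equivalent:\\
a) $n\leq2$ or $J$ is integrable;\\
b) the operator $(\dc u)^n$ is weakly continuous along decreasing sequences;\\
c) the operator $(\dc u)^n$ satisfies the domination principle.
\end{thr}

The implication a)$\Rightarrow$c) answers Question 1 of \cite{pl3}; for continuous functions it was proved in \cite{pl1} under additional hypotheses. When a) fails, b) fails already for smooth functions which decrease uniformly to a smooth one. In that case c) fails for continuous functions, whichever weak limit one takes as the definition (Corollary \ref{fail}). Both facts come from the following result.

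\begin{thr}\label{C}
Let $n\geq3$ and let $U\Subset M$ be an open set on which the Nijenhuis tensor has no zeros. Let $u$ be smooth and strictly psh near $\bar U$. For every $\ep>0$ there is $\psi\in\cC^\infty_0(U)$ such that $|\psi|<\ep$, the function $u+\psi$ is strictly psh and
$$\int_U(\dc(u+\psi))^n<\ep.$$
\end{thr}

On complex manifolds a similar phenomenon occurs for approximation in $L^1_{loc}$ (see \cite{l}), but never for uniform approximation.

Theorem \ref{A} is proved in section \ref{sMA}, together with the quasicontinuity of psh functions, and the other two theorems in section \ref{sH}. The form $(dd^cu)^n$ was studied for smooth potentials by Delano\"e \cite{d} and by Wang and Zhu \cite{wz}. Pli\'s \cite{pl3} used it on surfaces, where he noticed that it obeys a comparison principle but need not vanish on maximal functions. The main difficulty in higher dimension is that mixed products of the forms $dd^cu$ need not be positive, and that $\int u\,dd^cv\wedge T$ is not symmetric in $u$ and $v$. In section \ref{sest} we prove an approximate symmetry, and turn it into convergence in capacity by means of Ramsey's theorem.

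\section{preliminaries}

\subsection{almost complex manifold}
The structure $J$ is $\cC^\infty$ smooth. We assume that $n\geq2$, since for $n=1$ it is integrable and our results are classical. A fixed positive $(1,1)$-form $\omega$ defines the length of vectors and the Lebesgue measure. As in \cite{pl1} we write $d=\da+\db-\theta-\bar\theta$. The operator $\theta$ has bidegree $(2,-1)$ and order $0$, and it vanishes at a point exactly when the Nijenhuis tensor does.

For a real $1$-form $\xi$ put $\xi^c=\frac i2(\xi^{0,1}-\xi^{1,0})$, so that $\xi\wedge\xi^c=i\xi^{1,0}\wedge\xi^{0,1}\geq0$. For a smooth real function $u$ let $d^cu=(du)^c$. Then
$$dd^cu=i\,d\db u=H_u+\sigma_u+\bar\sigma_u,\qquad H_u=\dc u,\qquad\sigma_u=-i\theta\db u.$$
At each point the $(2,0)$-form $\sigma_u$ is a linear function of $du$. We write $\MA(u)=(dd^cu)^n$.

\subsection{semipositive forms}
A real $2$-form $\alpha$ is called \emph{semipositive} if its $(1,1)$ part is nonnegative, that is if $\alpha(X,JX)\geq0$ for all $X$.

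\begin{lm}\label{alg}
Let $\alpha=h+\sigma+\bar\sigma$ be semipositive, with $h$ of type $(1,1)$ and $\sigma$ of type $(2,0)$. Let $\xi,\eta$ be real $1$-forms and $t>0$. Then:\\
i) $\alpha^n\geq h^n+n(n-1)\,\sigma\wedge\bar\sigma\wedge h^{n-2}\geq h^n$, and the first inequality is an equality if $n=2$;\\
ii) $\xi\wedge\xi^c\wedge\alpha^{n-1}\geq\xi\wedge\xi^c\wedge h^{n-1}\geq0$;\\
iii) $|(\xi\wedge\eta^c-\eta\wedge\xi^c)\wedge\alpha^{n-1}|\leq t^{-1}\alpha^n+nt\,\xi\wedge\xi^c\wedge\eta\wedge\eta^c\wedge\alpha^{n-2}$.
\end{lm}

{\it Proof:} The $(k,k)$ part of $\alpha^k$ is
$$\sum_l\frac{k!}{l!^2(k-2l)!}\,\sigma^l\wedge\bar\sigma^l\wedge h^{k-2l}.$$
The form $\sigma^l\wedge\bar\sigma^l$ is positive, and $h$ and $\xi\wedge\xi^c$ are strongly positive. This gives i) and ii). The form
$$\gamma=\xi\wedge\eta^c-\eta\wedge\xi^c=-i\xi^{1,0}\wedge\eta^{1,0}+i\xi^{0,1}\wedge\eta^{0,1}$$
has no $(1,1)$ part, so $\alpha\pm t\gamma$ are semipositive. Also $\gamma^2=2\,\xi\wedge\xi^c\wedge\eta\wedge\eta^c$ and $\gamma^3=0$. Expanding $(\alpha\pm t\gamma)^n\geq0$ we get iii). $\;\Box$

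We will reduce mixed products of $2$-forms to powers by the identities
\begin{equation}\label{pol}
k!\,\alpha_1\wedge\ldots\wedge\alpha_k=\sum_{\emptyset\neq I\subset\{1,\ldots,k\}}(-1)^{k-|I|}\Big(\sum_{i\in I}\alpha_i\Big)^k,
\end{equation}
\begin{equation}\label{diff}
n!\,t^n\beta^n=\sum_{k=0}^n(-1)^{n-k}\binom nk(\alpha+kt\beta)^n.
\end{equation}

\subsection{plurisubharmonic functions}
Plurisubharmonic means upper semicontinuous, subharmonic along $J$-holomorphic discs and not identically $-\infty$ on any component. For smooth $u$ this says that $dd^cu$ is semipositive, and $u$ is strictly psh if $H_u>0$. We use two known results.

\begin{thr}[see \cite{p}, \cite{hl}]\label{ae}
A psh function $u$ is locally integrable and $u(z)=\operatorname{ess\,lim\,sup}_{w\to z}u(w)$ for all $z$. In particular, an inequality between two psh functions which holds almost everywhere holds everywhere.
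\end{thr}

\begin{thr}[Theorem 4.1 in \cite{hlp}]\label{reg}
On an almost complex manifold with a smooth strictly psh exhaustion function, every psh function is the limit of a decreasing sequence of smooth psh functions.
\end{thr}

A domain $\Omega=\{\rho<0\}\Subset M$ is \emph{strictly pseudoconvex} if $\rho$ is smooth and strictly psh near $\bar\Omega$ and $d\rho\neq0$ on $\da\Omega$. Small coordinate balls are of this kind. Theorem \ref{reg} applies to $\{\rho<c\}$ for small $c>0$, so a function which is psh near $\bar\Omega$ is a decreasing limit of psh functions in $\cC^\infty(\bar\Omega)$.

By Dini's lemma we mean the following fact. If upper semicontinuous functions $f_j$ on a compact set decrease to $f$, and $f<g$ with $g$ continuous, then $f_j<g$ for large $j$.

Fix an even smooth probability density $\vartheta$ supported in $[-1,1]$ and put $\rmax_s\{x,y\}=\int\max\{x+st,y\}\vartheta(t)\,dt$. This function of $(x,y)$ is smooth and convex, so it can be applied to psh functions, being also nondecreasing in $x$ and $y$. It is $1$-Lipschitz in each of these variables and nondecreasing in $s$. It lies between $\max$ and $\max+s$, and it equals $\max$ when $|x-y|\geq s$.

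\section{estimates for smooth plurisubharmonic functions}\label{sest}

In this section $\Omega=\{\rho<0\}$ is strictly pseudoconvex and all psh functions are smooth. Let $\cS$ be the set of smooth psh functions $w$ on $\Omega$ with $-1\leq w\leq0$. For an open set $O\subset\Omega$, a compact set $K\subset\Omega$ and a measurable function $f$ we put
$$\capa(O)=\sup_{w\in\cS}\int_O\MA(w),\qquad\|f\|_K=\sup_{w\in\cS}\int_K|f|\MA(w).$$
The seminorm $\|f\|_K$ ignores sets of Lebesgue measure zero, and it dominates a multiple of the $L^1(K)$ norm.

Let $\Delta_A$ be the set of differences $h=h'-h''$ of smooth psh functions on $\Omega$ with values in $[0,A]$. Every function in $\cC^\infty(\bar\Omega)$ belongs to some $\Delta_A$. If $h\in\Delta_A$, then
$$h^2=2h'^2+2h''^2-(h'+h'')^2\in\Delta_{4A^2}.$$
By multilinearity and (\ref{pol}), for $h_1,\ldots,h_n\in\Delta_A$ we have
\begin{equation}\label{mixed}
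\int_K|f|\,|dd^ch_1\wedge\ldots\wedge dd^ch_n|\leq C_nA^n\|f\|_K.
\end{equation}

Fix $K$. Choose $B>0$ with $B\rho\leq-3$ on $K$ and put $L=\{B\rho\leq-\frac12\}$. Let $\cP$ be the convex set of smooth psh functions $u$ on $\Omega$ such that $-2\leq u\leq0$ and $u=B\rho$ outside $L$. For $w\in\cS$ the function
$$\hat w=\rmax_{1/2}\{w-1,B\rho\}$$
belongs to $\cP$ and equals $w-1$ near $K$. The map $w\mapsto\hat w$ preserves order, and $|\hat w_1-\hat w_2|\leq|w_1-w_2|$.

\begin{prp}[Chern-Levine-Nirenberg inequality]\label{cln}
$\|1\|_K<\infty$ for every compact set $K\subset\Omega$.
\end{prp}

{\it Proof:} For $w\in\cS$, Lemma \ref{alg} and Stokes' theorem give
$$\int_K\MA(w)\leq\int_\Omega\MA(\hat w)=B^n\int_\Omega\MA(\rho).\;\;\Box$$

In the rest of this section $C$ denotes constants which depend only on $J$, $\omega$, $\rho$, $B$ and $A$. By (\ref{mixed}) and Proposition \ref{cln}, applied to $L$, we have $\int_\Omega|dd^cu_1\wedge\ldots\wedge dd^cu_n|\leq C$ for $u_1,\ldots,u_n\in\cP$.

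The next lemma replaces the symmetry of integration by parts.

\begin{lm}\label{sym}
Let $u,v,w\in\cP$, $f=u-v$ and $h\in\Delta_A$. Let $g$ be smooth near the range of $f$, with $g'>0$. Then
\begin{equation}\label{grad}
\int_\Omega g'(f)\,df\wedge d^cf\wedge(dd^ch)^{n-1}\leq C\|g(f)\|_L,
\end{equation}
\begin{equation}\label{asym}
\Big|\int_\Omega(f\,dd^ch-h\,dd^cf)\wedge(dd^cw)^{n-1}\Big|\leq\int_L\frac{\MA(w)}{g'(f)}+C\|g(f)\|_L.
\end{equation}
\end{lm}

{\it Proof:} The function $f$ is supported in $L$. By Stokes' theorem the left side of (\ref{grad}) equals $-\int_Lg(f)\,dd^cf\wedge(dd^ch)^{n-1}$, and (\ref{mixed}) applies. Similarly the left side of (\ref{asym}) equals
$$\Big|\int_L(df\wedge d^ch-dh\wedge d^cf)\wedge(dd^cw)^{n-1}\Big|.$$
Lemma \ref{alg} iii) with $t=g'(f)$ bounds it by
$$\int_L\frac{\MA(w)}{g'(f)}+n\int_Lg'(f)\,df\wedge d^cf\wedge dh\wedge d^ch\wedge(dd^cw)^{n-2}.$$
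Now $dh\wedge d^ch=\frac12dd^c(h^2)-h\,dd^ch$. By (\ref{pol}) the form $dh\wedge d^ch\wedge(dd^cw)^{n-2}$ is therefore a combination of boundedly many forms $(dd^c\varphi)^{n-1}$, whose coefficients are bounded functions, with $\varphi$ psh and $0\leq\varphi\leq C$. Each form $df\wedge d^cf\wedge(dd^c\varphi)^{n-1}$ is nonnegative by Lemma \ref{alg} ii). So we can replace the coefficients by their bound and apply (\ref{grad}) with $\varphi$ in place of $h$. $\;\Box$

\begin{crl}\label{stab}
Let $u,v\in\cS$ and let $\chi$ be a smooth function supported in $K$. Then
$$\int_K|\nabla(u-v)|^2\omega^n\leq C\|u-v\|_L,\qquad\Big|\int\chi(\MA(u)-\MA(v))\Big|\leq C_\chi\|u-v\|_L^{1/2}.$$
\end{crl}

{\it Proof:} Passing to $\hat u,\hat v$ we can assume instead that $u,v\in\cP$. Put $f=u-v$. The first inequality follows from Lemma \ref{alg} ii) and (\ref{grad}) with $g(x)=x$ and $h=\rho$. For the second one write
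$$\MA(u)-\MA(v)=n\int_0^1dd^cf\wedge(dd^cw_s)^{n-1}ds,\qquad w_s=su+(1-s)v\in\cP.$$
By (\ref{mixed}) and by (\ref{asym}) with $h=\chi$ and $g(x)=tx$,
$$\Big|\int\chi\,dd^cf\wedge(dd^cw_s)^{n-1}\Big|\leq C_\chi\big(\|f\|_L+t^{-1}+t\|f\|_L\big).$$
Since $\|f\|_L\leq C$, it remains to take $t=\|f\|_L^{-1/2}$. $\;\Box$

\begin{lm}\label{caplm}
If $u,v\in\cP$, $u\leq v$ and $\delta>0$, then
$$\|v-u\|_L\leq C\delta+C\delta^{-n-1}\int_\Omega(v-u)\MA(u).$$
\end{lm}

{\it Proof:} Put $O=\{v-u>2\delta\}$ and $E=\{v-u\geq\delta/2\}$. Let $w\in\cS$ and $0\leq t\leq\delta$. The psh function $\varphi=\rmax_{\delta/4}\{u,v+tw-3\delta/4\}$ equals $u$ outside the compact set $E$, and it equals $v+tw-3\delta/4$ on $O$. By Stokes' theorem
$$\int_O\MA(v+tw)\leq\int_E\MA(\varphi)=\int_E\MA(u)\leq\frac2\delta\int_\Omega(v-u)\MA(u).$$
Using (\ref{diff}) with step $\delta/n$ we get $\capa(O)\leq C\delta^{-n-1}\int_\Omega(v-u)\MA(u)$. Finally $\|v-u\|_L\leq2\delta\|1\|_L+2\capa(O)$. $\;\Box$

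The main estimate is the following. Ramsey's theorem is used in its proof much as in the construction of spreading models of Banach spaces (see \cite{bs}).

\begin{prp}\label{chain}
For every $\ep>0$ there is $N$ such that any chain $u_1\geq\ldots\geq u_N$ in $\cP$ has an index $a<N$ with $\|u_a-u_{a+1}\|_L<\ep$.
\end{prp}

{\it Proof:} Let $\eta>0$. For a tuple $\mathbf a=(a_0<\ldots<a_n)$ of indices and for $0\leq p\leq n$ put
$$\lambda_p(\mathbf a)=\int_\Omega u_{a_p}\bigwedge_{q\neq p}dd^cu_{a_q}.$$
These numbers are bounded by $C$. Colour the tuples by the integer parts of $\lambda_0/\eta,\ldots,\lambda_n/\eta$. Let $R>n$ be an integer. By the finite Ramsey theorem, if $N$ is large in terms of $R$ and $\eta$, there is a subchain $v_0\geq\ldots\geq v_R$ on whose tuples each $\lambda_p$ varies by at most $\eta$. From now on we consider only tuples of this subchain.

We claim that, if $R$ is large in terms of $\eta$, then for every $p<n$ some tuple satisfies $|\lambda_p-\lambda_{p+1}|\leq\eta$. Let $T$ be the product of the forms $dd^cv_a$ over the first $p$ and the last $n-1-p$ indices. By (\ref{pol}) it is a linear combination, with bounded constant coefficients, of forms $(dd^cw_I)^{n-1}$, where $w_I\in\cP$ are averages of these $v_a$. The measure $\mu=\sum_I\MA(w_I)$ has mass at most $C$. The remaining indices form $R-n+1$ consecutive pairs $(b,b+1)$, and the functions $v_b-v_{b+1}\geq0$ add up to at most $2$. So for one of these pairs $f=v_b-v_{b+1}$ satisfies $\int f\,d\mu\leq C/(R-n+1)$. For the tuple made of $b$, $b+1$ and the indices in $T$ we have
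$$\lambda_p-\lambda_{p+1}=\int_\Omega(f\,dd^cv_{b+1}-v_{b+1}\,dd^cf)\wedge T.$$
Apply (\ref{asym}) with $g(x)=2\tau\sqrt{x+\tau^4}$, where $0<\tau<1$. On $[0,2]$ we have $g\leq4\tau$ and $1/g'(x)\leq\tau+\tau^{-3}x$. Hence
$$|\lambda_p-\lambda_{p+1}|\leq C\tau+\frac{C}{\tau^3(R-n+1)}.$$
Choosing first $\tau$ and then $R$ proves the claim. It follows that $|\lambda_p(\mathbf a)-\lambda_q(\mathbf a')|\leq(2n+1)\eta$ for all $p,q,\mathbf a,\mathbf a'$.

Put $v=\frac1R(v_1+\ldots+v_R)\in\cP$. The integral $\int(v_0-v)\MA(v)$ is the mean of the numbers
$$\int_\Omega(v_0-v_a)\,dd^cv_{b_1}\wedge\ldots\wedge dd^cv_{b_n},\qquad1\leq a,b_1,\ldots,b_n\leq R.$$
If $a,b_1,\ldots,b_n$ are distinct, such a number has the form $\lambda_0(\mathbf a)-\lambda_q(\mathbf a')$. The other terms are bounded by $C$, and their proportion is at most $(n+1)^2/R$. So for large $R$ the integral is at most $(2n+2)\eta$, and Lemma \ref{caplm} gives
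$$\|v_0-v\|_L\leq C\delta+C\delta^{-n-1}\eta.$$
This is less than $\ep$ if we choose first $\delta$ and then $\eta$ small. If $v_0=u_a$, then $v\leq v_1\leq u_{a+1}$, so $0\leq u_a-u_{a+1}\leq v_0-v$. $\;\Box$

\section{operator $(dd^cu)^n$}\label{sMA}

\subsection{definition}
A locally uniformly bounded sequence $u_j$ on an open set $D$ converges to $u$ \emph{in capacity} if $\|u_j-u\|_K\to0$ for every strictly pseudoconvex $\Omega\Subset D$ and every compact $K\subset\Omega$.

\begin{prp}\label{mono}
A monotone, locally uniformly bounded sequence of psh functions converges in capacity to its pointwise limit.
\end{prp}

{\it Proof:} Fix $K\subset\Omega$. We can assume that the functions $u_j$ take values in $[-\frac34,-\frac14]$ near $\bar\Omega$. Let $u$ be their limit. By the monotone convergence theorem $\|u_j-u\|_K=\lim_k\|u_j-u_k\|_K$. So if the statement fails, then for some $\ep>0$ and every $N$ the sequence contains a chain $v_1\geq\ldots\geq v_N$ with $\|v_a-v_{a+1}\|_K>\ep$ for all $a<N$. If the $u_j$ belong to $\cS$, the chain $\hat v_1\geq\ldots\geq\hat v_N$ contradicts Proposition \ref{chain}. This proves the statement for smooth sequences.

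In general, by Theorem \ref{reg} and the smooth case, there are $w_a\in\cS\cap\cC^\infty(\bar\Omega)$ with $w_a>v_a$ on $\bar\Omega$ and with $\|w_a-v_a\|_K$ as small as we like. Choosing them one after another, we can arrange by Dini's lemma that $w_{a+1}\leq w_a$. The chain $\hat w_1\geq\ldots\geq\hat w_N$ gives the same contradiction. $\;\Box$

Let $u$ be locally bounded and psh. Near a given point choose smooth psh functions $u_j$ which decrease to $u$. By Proposition \ref{mono} and Corollary \ref{stab} the measures $\MA(u_j)$ converge weakly, and the limit does not depend on the sequence. These limits therefore define a positive regular Borel measure, which we denote by $\MA(u)$ or $(dd^cu)^n$. The inequalities of Corollary \ref{stab} pass to the limit. Their constants then depend also on a bound for the functions, and we obtain:

\begin{thr}\label{conv}
Locally bounded psh functions belong to $W^{1,2}_{loc}$. If psh functions $u_j$ converge in capacity to a locally bounded psh function $u$, then $u_j\to u$ in $W^{1,2}_{loc}$ and $\MA(u_j)\to\MA(u)$ weakly.
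\end{thr}

Together with Proposition \ref{mono} this proves the existence statement of Theorem \ref{A} and its part i). Uniqueness follows from Theorem \ref{reg}.

\begin{crl}[quasicontinuity]
Let $u$ be psh near $\bar\Omega$ and let $\ep>0$. There is an open set $O\subset\Omega$ with $\capa(O)<\ep$ such that the restriction of $u$ to $\Omega\setminus O$ is finite and continuous.
\end{crl}

{\it Proof:} The capacity is countably subadditive, so it is enough to work on an open set $V\Subset\Omega$. We can assume that $u\leq0$. The functions $\max\{u/k,-1\}$ increase to $0$ almost everywhere, so $\capa(V\cap\{u<-k\})\to0$ by Proposition \ref{mono}. Hence we can assume that $u$ is bounded. Let smooth psh functions $u_j$ decrease to $u$. Passing to a subsequence, we can make the capacities of the open sets $V\cap\{u_j-u>1/j\}$ add up to less than $\ep$. Outside their union the convergence is uniform on $V$. $\;\Box$

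\subsection{comparison principle}
We follow the scheme of \cite{bt2}, avoiding the positivity of mixed products.

\begin{lm}\label{weight}
Let smooth psh functions $u_j,v_j,w_j$ decrease to locally bounded functions $u,v,w$, and let $F:\mathbb R\to\mathbb R$ be Lipschitz. Then $F(u_j-v_j)\MA(w_j)\to F(u-v)\MA(w)$ weakly.
\end{lm}

{\it Proof:} Put $F_j=F(u_j-v_j)$, and let $\chi$ be a test function supported in $K\subset\Omega$. For $j\geq k$
$$\Big|\int\chi(F_j-F_k)\MA(w_j)\Big|\leq C(\|u_k-u\|_K+\|v_k-v\|_K),$$
and the right side tends to $0$ as $k\to\infty$. For fixed $k$ we have $\int\chi F_k\MA(w_j)\to\int\chi F_k\MA(w)$. As $k\to\infty$ the last integral tends to $\int\chi F(u-v)\MA(w)$ by dominated convergence. $\;\Box$

\begin{lm}\label{loc}
Let $u,v$ be locally bounded and psh on $D$. Then:\\
i) $\MA(\max\{u,v\})=\MA(u)$ on the set $\{u>v\}$;\\
ii) if $u=v$ outside a compact subset of $D$, then $\int_D(\MA(u)-\MA(v))=0$.
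\end{lm}

{\it Proof:} i) Locally let smooth psh functions $u_j,v_j$ decrease to $u,v$. Then $w_j=\rmax_{1/j}\{u_j,v_j\}$ decreases to $\max\{u,v\}$. For $F(x)=\max\{x-\ep,0\}$ and $j>1/\ep$ we have $F(u_j-v_j)\MA(w_j)=F(u_j-v_j)\MA(u_j)$. Apply Lemma \ref{weight} and let $\ep\to0$.

ii) For locally bounded psh functions define the signed measure $dd^cu_1\wedge\ldots\wedge dd^cu_n$ by (\ref{pol}). It is the weak limit of the corresponding products for decreasing smooth approximations. So it is additive in each argument, and it extends multilinearly to functions which are locally differences of bounded psh functions. By the identity $2ab=(a+b)^2-a^2-b^2$, applied to nonnegative psh functions $a,b$, these functions form an algebra. It contains the smooth functions.

Put $f=u-v$. Choose finitely many test functions $\chi_i$, each supported in a strictly pseudoconvex domain $\Omega_i\Subset D$, whose sum is $1$ near the support of $f$. Then
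$$\MA(u)-\MA(v)=\sum_i\sum_{k=0}^{n-1}dd^c(\chi_if)\wedge(dd^cu)^k\wedge(dd^cv)^{n-1-k}.$$
Let smooth psh functions $u_j,v_j$ decrease to $u,v$ on $\bar\Omega_i$. By the same identity $\chi_i(u_j-v_j)$ is a difference of two bounded decreasing sequences of smooth psh functions. So each term of the sum is the weak limit of the forms
$$dd^c(\chi_i(u_j-v_j))\wedge(dd^cu_j)^k\wedge(dd^cv_j)^{n-1-k}.$$
They are supported in the support of $\chi_i$, and their integrals vanish by Stokes' theorem. $\;\Box$

{\it Proof of Theorem \ref{A} ii):} Let $\ep>0$, $w=\max\{u,v-\ep\}$ and $E=\{u\leq v-\ep\}\Subset D$. By Lemma \ref{loc} the measures $\MA(w)$ and $\MA(u)$ agree outside $E$ and have the same mass on $E$. Hence
$$\int_{\{u<v-\ep\}}\MA(v)=\int_{\{u<v-\ep\}}\MA(w)\leq\int_E\MA(u)\leq\int_{\{u<v\}}\MA(u).$$
Now let $\ep\to0$. $\;\Box$

{\it Proof of Theorem \ref{A} iii):} Let $\psi$ be smooth and strictly psh on $D$. Fix $\ep>0$ and an open set $D'$ with $\{u<v-\ep\}\Subset D'\Subset D$. We work on $D'$, where we can assume that $v\leq0$ and $-1\leq\psi\leq0$. For $t>0$ put $v'=(1+t)v-\ep$ and $U=\{u<v'\}\Subset D'$. By ii) and the hypothesis
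$$(1+t)^n\int_U\MA(v)\leq\int_U\MA(u)\leq\int_U\MA(v)<\infty,$$
so $\MA(u)$ vanishes on $U$. Let $\delta>0$. Applying ii) to $u$ and $v'+s\psi$, we see that $\MA(v'+s\psi)$ vanishes on $\{u<v'-\delta\}$ for all $s\in[0,\delta]$. The identity (\ref{diff}) passes to the limit, so the volume form $\MA(\psi)$ also vanishes on this set. Thus $u\geq v'-\delta$ almost everywhere on $D'$, and everywhere by Theorem \ref{ae}. Letting $\delta,t\to0$ we get $u\geq v-\ep$ on $D'$, hence on $D$. $\;\Box$

\section{operator $(\dc u)^n$}\label{sH}

\subsection{definition}
Let $u$ be locally bounded and psh on $D$. A measure on an open set $V\subset D$ is a \emph{limit measure} of $u$ if it is the weak limit of $H_{u_j}^n$ for some smooth psh functions $u_j$ on $V$ which decrease to $u$. By Lemma \ref{alg} and Theorem \ref{conv} every limit measure is at most $\MA(u)$. The following construction is a relaxation in the sense of the calculus of variations.

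\begin{thr}\label{relax}
There is a unique measure $\mu_u$ on $D$ which is a limit measure of $u$ near every point and which majorises all limit measures of $u$. Moreover:\\
i) if psh functions $u_j$ decrease to $u$, then every weak cluster point of $\mu_{u_j}$ is at most $\mu_u$;\\
ii) if $u$ is smooth, then $\mu_u=H_u^n$;\\
iii) if $J$ is integrable, then $\mu_u=\MA(u)$, and if $n=2$, then $\mu_u=\MA(u)-2\sigma_u\wedge\bar\sigma_u$.
\end{thr}

{\it Proof:} Let $\Omega\Subset D$ be strictly pseudoconvex. Let $\chi_0\geq0$ be continuous with compact support in $\Omega$, and put $V=\{\chi_0>0\}$. Choose psh functions $\varphi_k\in\cC^\infty(\bar\Omega)$ which decrease strictly to $u$ on $\bar\Omega$. Let $\cV_k$ be the set of psh functions $v\in\cC^\infty(\bar\Omega)$ with $u<v<\varphi_k$ on $\bar\Omega$. By Dini's lemma every sequence $v_k\in\cV_k$ has a subsequence which decreases to $u$. The numbers
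$$a_k=\sup_{v\in\cV_k}\int\chi_0H_v^n$$
are finite by Proposition \ref{cln}, and they decrease to some $a$. So there is a decreasing sequence $v_j\in\cV_j$ such that $H_{v_j}^n$ converges weakly on $\Omega$ to a measure $\mu$ with $\int\chi_0\,d\mu=a$.

We claim that $\mu'\leq\mu$ for every limit measure $\mu'$ on an open set $V'\subset V$. Let $v_j'$ be the sequence which defines $\mu'$. Take $\chi\in\cC^\infty(\bar\Omega)$ and $\delta>0$ with $\{\chi\geq-2\delta\}\subset V'$. Passing to a subsequence of $v_j'$, we can assume that $v_j'<v_j$ on this compact set. Choose a positive $\psi\in\cC^\infty(\bar\Omega)$ such that $\psi$ and $\psi+\chi$ are psh. For $\ep>0$ put
$$w_j=\begin{cases}\rmax_{\ep\delta}\{v_j+\ep\psi,\;v_j'+\ep(\psi+\chi)\}&\mbox{on }\{\chi>-2\delta\},\\ v_j+\ep\psi&\mbox{on }\{\chi<-\delta\}.\end{cases}$$
The two formulas agree on the overlap. Given $k$, fix $\ep$ so small that $w_j\in\cV_k$ for all $j>k$. On $\{\chi<-\delta\}$ we have $H_{w_j}^n\geq H_{v_j}^n$. On $\{\chi>2\delta\}$ we have $H_{w_j}^n\geq H_{v_j'}^n$ outside the set $E_j=\{\chi\geq2\delta,\ v_j-u\geq\ep\delta\}$. Proposition \ref{mono}, applied on finitely many small balls in $V'$, shows that $\int_{E_j}H_{v_j'}^n\leq\int_{E_j}\MA(v_j')\to0$. Therefore
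$$a_k\geq\int_{\{\chi<-\delta\}}\chi_0\,d\mu+\int_{\{\chi>2\delta\}}\chi_0\,d\mu'.$$
Letting $k\to\infty$ and $\delta\to0$ we get $\int_{\{\chi>0\}}\chi_0\,d\mu'\leq\int_{\{\chi\geq0\}}\chi_0\,d\mu$. We can take $\chi$ positive on a given compact subset of $V'$ and negative outside an arbitrarily small neighbourhood of it, so the claim follows. By the claim the measures $\mu|_V$ agree on overlaps, and they define $\mu_u$. Uniqueness is clear.

i) Let a subsequence of $\mu_{u_j}$ converge to $\nu$. For fixed $k$ and large $j$ we have $u_j<\varphi_k$ on $\bar\Omega$. By the construction above and Dini's lemma, $\mu_{u_j}|_V$ is then a weak limit of measures $H_v^n$ with $v\in\cV_k$. A diagonal argument shows that $\nu|_V$ is a limit measure of $u$.

ii) The constant sequence gives $\mu_u\geq H_u^n$. Given a point $p$ and $\ep>0$, choose a smooth function $\ell$ with $d\ell=-du$ and $H_\ell=\ep\omega$ at $p$. Near $p$ it is psh, so $H_v^n\leq H_{v+\ell}^n\leq\MA(v+\ell)$ for smooth psh $v$. Thus $\mu_u\leq\MA(u+\ell)$ near $p$. The right side is a smooth form, and it equals $(H_u+\ep\omega)^n$ at $p$ because $\sigma_{u+\ell}(p)=0$. As $p$ and $\ep$ are arbitrary, $\mu_u\leq H_u^n$.

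iii) The formulas hold for smooth functions by Lemma \ref{alg}, and they pass to the limit by Theorem \ref{conv}. $\;\Box$

We put $(\dc u)^n=\mu_u$. For $n=2$ this is the operator of \cite{pl1}, since the latter is continuous in $W^{1,2}_{loc}$. So the first part of Theorem \ref{B} is proved. The implication a)$\Rightarrow$b) follows from part iii) above and Theorem \ref{conv}. For integrable $J$ condition c) is contained in Theorem \ref{A}.

\subsection{domination principle on surfaces}
We absorb the term $\sigma_u\wedge\bar\sigma_u$ by adding a convex function of $v$. A similar device is used in \cite{pl3} for the homogeneous equation.

\begin{thr}\label{surf}
If $n=2$, then $(\dc u)^2$ satisfies the domination principle.
\end{thr}

{\it Proof:} Let $\psi$ be smooth and strictly psh on $D$, let $\mu_u\leq\mu_v$ and $\varliminf_{\da D}(u-v)\geq0$. Suppose that $v>u$ somewhere. By Theorem \ref{ae} the essential supremum of $v-u$ is a positive number $3\ep$. Let $K$ be the closure of $\{v-u>\ep\}$, and take an open set $D'$ with $K\subset D'\Subset D$. For small $t>0$ the function $v+t(e^v+\psi)-u$ has essential supremum $S>2\ep$ on $D'$, and it is at most $2\ep$ on $D'\setminus K$. So there is $p\in K$ such that its essential supremum on every neighbourhood of $p$ in $D'$ equals $S$.

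Take a strictly pseudoconvex coordinate ball $\Omega=\{|z|<r\}\Subset D'$ centred at $p$. Choose $t'>0$ such that $\varphi=t\psi-t'|z|^2$ is strictly psh near $\bar\Omega$, and put
$$\tilde v=v+te^v+\varphi,\qquad g=\tilde v-u.$$
The essential supremum of $g$ on $\Omega$ is $S$, and $g\leq S-t'|z|^2$ everywhere on $\bar\Omega$ by Theorem \ref{ae}. Let smooth psh functions $u_j,v_j$ decrease to $u,v$ on $\bar\Omega$. Put $\tilde v_j=v_j+te^{v_j}+\varphi$, $g_j=\tilde v_j-u_j$ and $s_0=t'r^2/8$. After passing to a subsequence of $v_j$, Dini's lemma gives $g_j<S-s_0$ on $\{r/2\leq|z|\leq r\}$.

For $0<s<s_0$ let $f_j=\max\{g_j-S+s,0\}$ and $f=\max\{g-S+s,0\}$. These functions on $\Omega$ are supported in $\{|z|\leq r/2\}$, and $0\leq f\leq s$. Below $c,C>0$ do not depend on $j$ or $s$. By Stokes' theorem
$$\int f_j(\MA(\tilde v_j)-\MA(u_j))=-\int df_j\wedge d^cf_j\wedge H_{\tilde v_j+u_j}\leq-c\int|\nabla f_j|^2\omega^2.$$
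By Lemma \ref{weight} and the lower semicontinuity of the Dirichlet integral,
\begin{equation}\label{s1}
\int f(\MA(\tilde v)-\MA(u))\leq-c\int|\nabla f|^2\omega^2.
\end{equation}

On the other hand $H_{\tilde v_j}\geq H_{v_j}+c(\omega+dv_j\wedge d^cv_j)$. Squaring and passing to the limit we get
$$\mu_{\tilde v}\geq\mu_v+c(1+|\nabla v|^2)\omega^2\geq\mu_u+c(1+|\nabla v|^2)\omega^2.$$
We also have
$$|\sigma_{\tilde v}\wedge\bar\sigma_{\tilde v}-\sigma_u\wedge\bar\sigma_u|\leq C|\nabla g|(1+|\nabla v|+|\nabla g|)\,\omega^2.$$
By Theorem \ref{relax} iii) and the Cauchy-Schwarz inequality these two estimates give $\MA(\tilde v)-\MA(u)\geq(c-C|\nabla g|^2)\omega^2$. Since $\nabla g=\nabla f$ almost everywhere on $\{f>0\}$, (\ref{s1}) yields
$$c\int f\omega^2\leq(Cs-c)\int|\nabla f|^2\omega^2.$$
For small $s$ this forces $f=0$ almost everywhere, which contradicts the definition of $S$. $\;\Box$

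\subsection{higher dimensions}
From now on $n\geq3$. We prove Theorem \ref{C} by inserting truncated logarithmic poles with very flat level sets. At such a pole a fixed part of the mass of $\MA(u)$ is carried by the terms which contain $\sigma_u$.

In complex coordinates $z$ we say that $J$ has the matrix $Q$ if the forms $\alpha_k=dz_k+\sum_lQ_{kl}\,d\bar z_l$ span the $(1,0)$-forms. Put $\omega_0=i\sum dz_k\wedge d\bar z_k$.

\begin{lm}\label{coord}
Suppose that $\theta\neq0$ at $p$, and let $h$ be a positive $(1,1)$-form at $p$. There are coordinates centred at $p$ in which $h=\omega_0$ at $p$ and the matrix of $J$ satisfies
$$Q_{kl}=\sum_mb_{klm}\bar z_m+O(|z|^2),\qquad b_{klm}=-b_{kml},\qquad|b_{n12}|\geq c|b|>0,$$
where $c$ depends only on $n$.
\end{lm}

{\it Proof:} Start with coordinates in which $J$ and $h$ are standard at $p$. Then $Q_{kl}=\sum_m(a_{klm}z_m+a'_{klm}\bar z_m)+O(|z|^2)$. Replace $z_k$ by
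$$z_k+\sum_{l,m}\Big(a_{klm}z_m+\frac12a'_{klm}\bar z_m\Big)\bar z_l$$
and renormalise the forms $\alpha_k$. This removes $a_{klm}$ and the part of $a'_{klm}$ which is symmetric in $l,m$. Now $d\alpha_k=\sum b_{klm}\,d\bar z_m\wedge d\bar z_l$ at $p$, so $b\neq0$.

Under unitary changes of coordinates $b$ transforms as the map $b(X,Y)=(\sum_{l,m}b_{klm}\bar X_l\bar Y_m)_k$. The maximum of $|\langle b(e_1,e_2),e_3\rangle|$ over orthonormal triples is a seminorm on the space of such maps, and it suffices to show that it is a norm. If it vanishes, then $b(X,Y)\wedge X\wedge Y=0$ for all $X,Y\in\mathbb C^n$. This is a polynomial identity in $X,Y,\bar X,\bar Y$, so $b(X',Y')\wedge X\wedge Y=0$ for all $X,Y,X',Y'$. As $n\geq3$, we get $b=0$. $\;\Box$

\begin{lm}\label{step}
There is $\gamma\in(0,1)$, depending only on $n$, with the following property. Let $u$ be smooth and strictly psh near a point $p$ where $\theta\neq0$. Let $B_r=\{|z|<r\}$ in the coordinates of Lemma \ref{coord} for $h=H_u(p)$. For all small $r$ there is $\psi_r\in\cC_0^\infty(B_r)$ such that $u+\psi_r$ is strictly psh, $\sup|\psi_r|\to0$ as $r\to0$, and
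$$\int_{B_r}H_{u+\psi_r}^n\leq(1-\gamma)\int_{B_r}H_u^n.$$
\end{lm}

{\it Proof:} In this proof $c,C>0$ depend only on $n$, while $r$ is small in terms of all the data. Put $x=z/r$. Let $\nu_1=\ldots=\nu_{n-1}=1$, $\nu_n=3$ and $\delta_sy=(s^{\nu_k}y_k)_k$. For $0<s\leq1$ we also use the coordinates $y$ given by $x=\delta_sy$. In them $J$ has the matrix
$$Q^s_{kl}(y)=s^{\nu_l-\nu_k}Q_{kl}(r\delta_sy).$$
Since $Q(0)=0$, $|DQ|\leq C|b|$ on $B_r$ and $\nu_l-\nu_k\geq-2$, we have
\begin{equation}\label{Qs}
\|Q^s\|_{\cC^1(\{|y|\leq1\})}\leq Cr|b|/s.
\end{equation}

{\it Step 1: the pole.} Define a smooth function $G$ on $\mathbb C^n\setminus\{0\}$ by $G(\delta_sy)=\log s$ for $|y|=1$ and $s>0$. Then $G\circ\delta_\lambda=G+\log|\lambda|$ for complex $\lambda\neq0$. So the holomorphic vector field $E=\sum\nu_ky_k\,\da/\da y_k$ satisfies $EG=\frac12$, and it lies in the kernel of the standard complex Hessian of $G$. On the unit sphere this Hessian is positive on the complex tangent hyperplanes, which are transversal to $E$. Hence for the standard structure and $0<\tau\leq1$ we have $dd^cG+\tau\,dG\wedge d^cG\geq c\tau\omega_0$ on the unit sphere.

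Passing to a structure whose matrix has a small $\cC^1$ norm $\eta$ changes $J$, $dd^cG$ and $d^cG$ on the sphere by at most $C\eta$. By (\ref{Qs}) there is therefore $\Lambda\geq1$, depending only on $n$, with the following property. Put $s_0=\Lambda r|b|$. For $s_0\leq s\leq1$, at the points where $G(x)=\log s$,
\begin{equation}\label{pos}
\Big(dd^cG+\frac{s_0}s\,dG\wedge d^cG\Big)(X,JX)\geq c\,\frac{s_0}s\,|X|^2.
\end{equation}
Here $d^c$ refers to $J$, and $|X|$ is the Euclidean length in the coordinates $y=\delta_s^{-1}x$.

As in Chirka's function $\log|z|+A|z|$ (see \cite{r}), we correct $G$ by a convex function. Let $\Phi(t)=0$ for $t\leq0$ and $\Phi(t)=\int_0^te^{-1/\tau}d\tau$ for $t>0$. Then $0\leq\Phi'\leq1$ and $\Phi''=t^{-2}\Phi'\geq e^{-t}\Phi'$ for $t>0$. By (\ref{pos}) the smooth function
$$V(x)=\Phi(G(x)-\log s_0)-\Phi(-\log s_0),$$
which is constant near $0$, is psh on $\{|x|<1\}$. We have $|V|\leq|\log s_0|$ there, and the $\cC^2$ norm of $V$ on $\{\frac12\leq|x|\leq1\}$ is at most $C$.

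Fix $\chi\in\cC_0^\infty(\{|x|<1\})$ with $\chi=1$ on $\{|x|\leq\frac12\}$. In the coordinates $x$, as $r\to0$, the structure $J$ tends in $\cC^1$ to the standard one. The forms $r^{-2}H_u$, $H_{|x|^2}$ and $dd^c|x|^2$ tend uniformly to $\omega_0$. So there is $a>0$, depending only on $n$, such that $\psi=a\chi V$ satisfies $H_\psi\geq-\frac12H_{|x|^2}$. Put $\psi_r(z)=r^2\psi(z/r)$. Then $u+\psi_r$ is strictly psh and $|\psi_r|\leq Cr^2|\log s_0|\to0$. For fixed $\ep\in(0,1)$ and small $r$ the function $W=(1+\ep)|x|^2+\psi$ is psh, and
\begin{equation}\label{major}
0\leq r^{-2}H_{u+\psi_r}\leq H_W.
\end{equation}

{\it Step 2: the loss of mass.} We claim that
$$I_r=\int_{\{|x|<1\}}\sigma_W\wedge\bar\sigma_W\wedge H_W^{n-2}\geq c_1$$
for small $r$, where $c_1>0$ depends only on $n$. The integrand is nonnegative. We use the coordinates $y$ with $s=e^2s_0$ and integrate only over the shell $\Sigma=\{-1\leq G(y)\leq0\}$. On $\Sigma$, up to an additive constant,
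$$W=W_0+(1+\ep)|\delta_sy|^2,\qquad W_0=a\Phi(G(y)+2).$$
The second term is psh and tends to $0$ in $\cC^2$ as $r\to0$. By (\ref{pos}) we have $H_W(X,JX)\geq c|X|^2$ on $\Sigma$. The ratio $r/s=(e^2\Lambda|b|)^{-1}$ is constant, so $Q^s$ converges in $\cC^1$ to the matrix of the structure with $(1,0)$-forms
$$\alpha_k=dy_k\quad(k<n),\qquad\alpha_n=dy_n+\sum_{l,m<n}\beta_{lm}\bar y_m\,d\bar y_l,\qquad\beta_{lm}=\frac{b_{nlm}}{e^2\Lambda|b|}.$$
Here $|\beta|\leq e^{-2}$ and $|\beta_{12}|\geq c$. For this structure the coefficient of $\alpha_n$ in $\da W_0$ is $\da W_0/\da y_n$, and $d\alpha_k=0$ for $k<n$. Since $\bar\sigma_W=-i(d\da W)^{0,2}$, we get uniformly on $\Sigma$
$$\bar\sigma_W\to-i\,\frac{\da W_0}{\da y_n}\sum_{l,m<n}\beta_{lm}\,d\bar y_m\wedge d\bar y_l.$$
Hence $\varliminf_{r\to0}I_r\geq c\int_\Sigma|\da W_0/\da y_n|^2\omega_0^n$. The last integral is positive and depends only on $n$, which proves the claim.

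{\it Step 3.} By (\ref{major}), Lemma \ref{alg} i) and Stokes' theorem,
$$r^{-2n}\int_{B_r}H_{u+\psi_r}^n\leq\int_{\{|x|<1\}}\MA(W)-I_r\leq(1+\ep)^n\int_{\{|x|<1\}}\MA(|x|^2)-c_1.$$
Both the last integral and $r^{-2n}\int_{B_r}H_u^n$ tend to $\int_{\{|x|<1\}}\omega_0^n$. It remains to take $\ep$ small in terms of $n$. $\;\Box$

{\it Proof of Theorem \ref{C}:} Consider the closed balls $\bar B_r\subset U$ of Lemma \ref{step}, centred at all points of $U$, with $r$ so small that $|\psi_r|<\ep/2$. For small $r$ they have uniformly bounded eccentricity in the metric given by $H_u$. By the Vitali covering theorem, finitely many disjoint ones carry at least half of the mass of $H_u^n$ on $U$. Let $u_1$ be obtained from $u$ by adding the corresponding functions $\psi_r$. Then $u_1$ is smooth and strictly psh near $\bar U$, $u_1-u\in\cC_0^\infty(U)$, $|u_1-u|<\ep/2$ and
$$\int_UH_{u_1}^n\leq\Big(1-\frac\gamma2\Big)\int_UH_u^n.$$
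We repeat this with $u_1$ and $\ep/4$, and so on. Since $\gamma$ depends only on $n$, finitely many steps suffice. $\;\Box$

\begin{crl}\label{fail}
Let $n\geq3$ and let $\Omega$ be a strictly pseudoconvex domain on which $\theta$ has no zeros. Let $u_0$ be smooth and strictly psh near $\bar\Omega$. Then:\\
i) there are smooth psh functions $u_j$ which decrease uniformly to $u_0$ and satisfy $\int_\Omega(\dc u_j)^n\to0$;\\
ii) $u_0$ is a uniform limit of psh functions $u\in\cC(\bar\Omega)$ with $u=u_0$ on $\da\Omega$ and $\mu_u=0$. For such $u$, every sequence of smooth psh functions $u_j$ which decreases to $u$ satisfies $(\dc u_j)^n\to0$ weakly.
\end{crl}

{\it Proof:} i) Take $u_j=u_0+\psi_j+3\cdot4^{-j}$, where $\psi_j$ is given by Theorem \ref{C} for $\ep=4^{-j}$.

ii) Let $X$ be the closure in $\cC(\bar\Omega)$ of the set of smooth strictly psh functions which equal $u_0$ near $\da\Omega$. It is a complete metric space of psh functions. Take continuous functions $\chi_k\geq0$ with compact supports in $\Omega$ which increase to $1$. A uniformly convergent sequence becomes decreasing after passing to a subsequence and adding constants which tend to $0$. So by Theorem \ref{relax} i) the sets
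$$X_k=\Big\{u\in X:\int\chi_k\,d\mu_u<\frac1k\Big\}$$
are open. They are dense by Theorem \ref{C} and Theorem \ref{relax} ii). By Baire's theorem $\bigcap_kX_k$ is dense, and $\mu_u=0$ for $u$ in this intersection. The last statement holds because $\mu_u$ majorises all limit measures. $\;\Box$

{\it End of the proof of Theorem \ref{B}:} After Theorem \ref{surf} it remains to show that b) and c) fail when $n\geq3$ and $J$ is not integrable. In that case some small ball $\Omega=\{\rho<0\}$ satisfies the assumptions of Corollary \ref{fail}, and we take $u_0=\rho$. Part i) shows that b) fails. Part ii) gives a continuous psh function $u$ which vanishes on $\da\Omega$, is negative somewhere and has $(\dc u)^n=0$. Comparing $u$ with $v=0$ we see that c) fails. $\;\Box$

On surfaces, negligible sets are pluripolar (see \cite{pl3}). We do not know whether this remains true for $n\geq3$.

\begin{thebibliography}{9999}
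\bibitem[B-T1]{bt1} E. Bedford, B. A. Taylor, \textit{The Dirichlet problem for a complex Monge-Amp\`ere equation}, Invent. Math. 37 (1976), 1-44.
\bibitem[B-T2]{bt2} E. Bedford, B. A. Taylor, \textit{A new capacity for plurisubharmonic functions}, Acta Math. 149 (1982), 1-40.
\bibitem[B-S]{bs} A. Brunel, L. Sucheston, \textit{On $B$-convex Banach spaces}, Math. Systems Theory 7 (1974), 294-299.
\bibitem[D]{d} Ph. Delano\"e, \textit{Sur l'analogue presque-complexe de l'\'equation de Calabi-Yau}, Osaka J. Math. 33 (1996), 829-846.
\bibitem[H-L]{hl} F. R. Harvey, H. B. Lawson, \textit{Potential theory on almost complex manifolds}, Ann. Inst. Fourier 65 (2015), 171-210.
\bibitem[H-L-P]{hlp} F. R. Harvey, H. B. Lawson, S. Pli\'s, \textit{Smooth approximation of plurisubharmonic functions on almost complex manifolds}, Math. Ann. 366 (2016), 929-940, arXiv:1411.7137.
\bibitem[L]{l} P. Lelong, \textit{Discontinuit\'e et annulation de l'op\'erateur de Monge-Amp\`ere complexe}, Lecture Notes in Math. 1028, Springer, 1983, 219-224.
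\bibitem[P]{p} N. Pali, \textit{Fonctions plurisousharmoniques et courants positifs de type $(1,1)$ sur une vari\'et\'e presque complexe}, Manuscripta Math. 118 (2005), 311-337.
\bibitem[Pl1]{pl1} S. Pli\'s, \textit{Monge-Amp\`ere operator on four dimensional almost complex manifolds}, arXiv:1305.3461.
\bibitem[Pl2]{pl2} S. Pli\'s, \textit{On regularization of $J$-plurisubharmonic functions}, arXiv:1402.6872.
\bibitem[Pl3]{pl3} S. Pli\'s, \textit{On the relative capacity on almost complex surface}, arXiv:1809.11006.
\bibitem[R]{r} J.-P. Rosay, \textit{Pluri-polarity in almost complex structures}, arXiv:0902.4452.
\bibitem[W-Z]{wz} H. Wang, P. Zhu, \textit{On a generalized Calabi-Yau equation}, Ann. Inst. Fourier 60 (2010), 1595-1615.
\end{thebibliography}
\end{document}
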